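# The optimal sub-Gaussian bound can be approximated in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Concentration inequalities and majorization algorithms both replace a log-partition function by a quadratic upper bound. The best such bound is known for two outcomes and for a few special distributions. In general, even checking a proposed bound is a nonconvex problem in high dimension, and the existing general methods take quasi-polynomial time. We show that the optimal sub-Gaussian variance proxy of any distribution on $n$ points, in any dimension, can be approximated to relative error $\varepsilon$ by a randomized algorithm in time $n^{O(\log(1/\varepsilon))}$ times a polynomial in the input size. The same holds for the best matrix-valued bound under a general monotone convex criterion. Under the gap exponential time hypothesis, the exponent must tend to infinity as $\varepsilon\to0$. The problem thus has a polynomial-time approximation scheme but, under that hypothesis, no scheme with a fixed exponent.

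## 1 Introduction

Let $X$ be a centered random vector with finitely many values. A symmetric matrix $B$ is a *valid bound* for $X$ if

$$\log \mathrm E\, e^{\langle t,X\rangle}\le \tfrac12\, t^\top Bt\qquad\text{for all }t. \tag{1}$$

The smallest $\sigma^2$ for which $\sigma^2I$ is valid is the optimal *variance proxy*. A valid bound gives Gaussian tail estimates for sums of independent copies of $X$. It also gives a tangent quadratic majorizer of a log-partition function, as used to fit multinomial logistic and other log-linear models. An oversized bound makes confidence sets too wide and optimization steps too short.

This paper asks how closely the best bound can be approached in polynomial time. The valid bounds form a convex set, but membership in it is not easy to test. Both sides of (1) are convex in $t$, and their difference can have many local maxima. A nearby problem is known to be hard: the largest fourth moment of $\langle t,X\rangle$ over unit vectors has no polynomial-time constant-factor approximation under the exponential time hypothesis (Barak et al., 2012). To our knowledge, it has been open whether the variance proxy admits one.

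We make two main contributions. In Section 5, we give a polynomial-time approximation scheme for the variance proxy and for the best matrix bound. It places no restriction on the dimension, the support points or their probabilities. In Section 6, we show under standard hypotheses that the degree of the polynomial has to depend on the accuracy. That section also compares our method with algorithms for the mode of a Gaussian mixture.

## 2 Illustration and Preview of Main Results

Suppose one of $n\ge3$ classes is drawn uniformly, and let $X$ be its centered indicator vector. The covariance matrix has norm $1/n$, and the bound of Böhning (1992) gives $\sigma^2\le1/2$. The true value is

$$\sigma^2=\frac{n-2}{2(n-1)\log(n-1)},$$

the critical temperature of the mean-field Potts model (Ellis and Wang, 1990). For $n=1000$, these three numbers are $0.001$, $0.5$ and about $0.072$. The true value is determined by a *contact point*, a nonzero $t$ at which (1) is an equality for $B=\sigma^2I$. Symmetry reveals the contact points in this example. In general we have to search for them.

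To see why a search can succeed, scale $X$ so that $\sigma=1$. A contact point is the mean of an exponentially tilted distribution. Let $k$ be the relative entropy of that distribution with respect to the law of $X$. We will show that the contact point has squared length $2k$, while the tilted distribution has total variance at most $2\log n$.

An average of $m\approx\log n/(\varepsilon k)$ tilted draws therefore locates the contact point accurately enough. We cannot make these draws, because the tilt is unknown. However, $m$ ordinary draws imitate them with probability roughly $e^{-mk}=n^{-1/\varepsilon}$, and $k$ has cancelled. Updating the tilt in stages, with twice as many draws at each stage, reduces the exponent to order $\log(1/\varepsilon)$.

**Theorem 1** (preview). *For every fixed $\varepsilon>0$, the variance proxy of a finitely supported random vector can be approximated to relative error $\varepsilon$ in randomized polynomial time.*

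## 3 Related Work

Hoeffding (1963) bounded the variance proxy of a real variable in terms of its range. The optimal value for two outcomes is due to Kearns and Saul (1998). It coincides with the logistic bound of Jaakkola and Jordan (2000), whose optimality is studied by de Leeuw and Lange (2009) and Anceschi et al. (2024). Marchal and Arbel (2017) and Atouani, Marchal and Arbel (2025) determine optimal proxies for further families.

A second line of work constructs explicit valid matrices for many outcomes (Böhning, 1992; Bouchard, 2007; Jebara and Choromanska, 2012; Browne and McNicholas, 2015). These are cheap to evaluate, but we know of no guarantee that places them within a constant factor of the optimum. Choosing among valid matrix bounds by minimizing a monotone convex objective is the formulation that Harshaw, Middleton and Sävje (2021) use for variance estimation. Their feasible set has an explicit semidefinite description, whereas testing feasibility is the main difficulty here.

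The closest results are algorithmic. Diakonikolas et al. (2025) prove that the moment bounds of a sub-Gaussian distribution have sum-of-squares certificates. For $n$ equally likely points, using moments of order up to $\log n$ then approximates $\sigma^2$ within a constant factor in quasi-polynomial time. Testing (1) can also be viewed as finding the mode of a Gaussian mixture. Lee et al. (2021) and Luo, Musco and Widdershoven (2023) approximate such modes in high dimension in time $n^{\operatorname{polylog} n}$.

Our proofs use several known ideas. Approximating a mean by a short random average is Maurey's empirical method (Pisier, 1981). Our update is a sampled version of the mean-shift step of Fukunaga and Hostetler (1975). Theorem 2 uses the ellipsoid method (Grötschel, Lovász and Schrijver, 1988). The lower bound packs several Boolean variables into one coordinate, as in Traxler (2008).

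## 4 Quadratic Bounds and Their Contact Points

### 4.1 Preliminaries

The input consists of rational points $x_1,\dots,x_n\in\mathbb R^d$ and positive rational probabilities $p_1,\dots,p_n$, written with $S$ bits in total. The random vector $X$ with this law is centered and not identically zero. Write $\Sigma$ for its covariance, $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $D(\cdot\|\cdot)$ for relative entropy. Put

$$L=\log n,\qquad \Lambda=\max_i\log(1/p_i),\qquad r=\max_i|x_i|.$$

The log-partition function and the tilted distributions are

$$\psi(t)=\log\sum_ip_ie^{\langle t,x_i\rangle},\qquad q_t(i)=p_ie^{\langle t,x_i\rangle-\psi(t)}.$$

With $R(t)=2\psi(t)/|t|^2$, we have $\sigma^2=\sup_{t\ne0}R(t)$.

We describe the algorithms in real arithmetic, with elementary functions and symmetric eigendecompositions as primitives. The proof of Theorem 1 ends with a comment on finite precision. Proofs are collected in the supplement.

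The first lemma brackets $\sigma^2$ and shows that the covariance accounts for small $t$.

**Lemma 1.** *We have $\|\Sigma\|\le\sigma^2$ and $r^2/(2\Lambda)\le\sigma^2\le r^2$. If $\sigma=1$, then $R(t)\le\|\Sigma\|+8|t|$ for $0<|t|\le1$.*

### 4.2 The Optimal Tilt Has Small Variance

Define $G(t)=\psi(t)-|t|^2/2$. When $\sigma=1$, the maximum of $G$ is zero, and the contact points are its nonzero maximizers. The next lemma requires neither this scaling nor that $X$ be centered.

**Lemma 2.** *Let $t_*$ be a global maximizer of $G$, and let $q_*=q_{t_*}$. Then:*

*(a) $\sum_iq_*(i)\,x_i=t_*$;*

*(b) $D(q_*\|q_t)+\bigl(G(t_*)-G(t)\bigr)=|t-t_*|^2/2$ for every $t$;*

*(c) $\sum_iq_*(i)\,|x_i-t_*|^2\le2L$.*

Both terms on the left of (b) are nonnegative. A point near $t_*$ therefore has a nearly maximal value of $G$, and its tilt is a good substitute for $q_*$. Part (c) is the reason the dimension does not enter the exponent.

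## 5 Constructing Optimal Bounds

### 5.1 The Doubling Procedure

The following procedure takes a distribution $\nu$ on $\{1,\dots,n\}$, a batch size $m$, a scale $s>0$ and a number of stages $J$.

> **Doubling$(\nu,m,s,J)$**
>
> 1. Draw $m$ independent indices from $\nu$. Let $t_0$ be the average of the corresponding points, divided by $s$.
> 2. For $j=1,\dots,J$, draw $2^jm$ independent indices from $q_{t_{j-1}}$. Let $t_j$ be the average of the corresponding points, divided by $s$.
> 3. Return $t_J$.

**Proposition 1.** *Let $t_*$ and $q_*$ be as in Lemma 2. Suppose that*

$$m\,D(q_*\|\nu)\le2L,\qquad s\ge1,\qquad (s-1)^2|t_*|^2\le \frac{L}{2^Jm}.$$

*Then $|t_J-t_*|^2\le 6L/(2^Jm)$ with probability at least $n^{-6J-4}/4$.*

Each stage halves the squared error and costs only a fixed power of $n$ in probability. The batch becomes twice as large, but the bound on the relative entropy per draw is also halved.

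### 5.2 The Variance Proxy

The right scale and initial batch size are unknown, so we try a short list of each. Given $\varepsilon,\delta\in(0,1/2]$, set

$$J=\lceil\log_2(12/\varepsilon)\rceil,\qquad M=2^J\cdot 256L/\varepsilon^2,\qquad \eta=\frac1{2\sqrt{\Lambda M}}.$$

> **Proxy$(\varepsilon,\delta)$**
>
> 1. Let $s$ range over the numbers $r^2(1+\eta)^{-a}$, $a=0,1,\dots$, that are at least $r^2/(2\Lambda)$.
> 2. Let $m$ range over $1,2,4,\dots$ up to $256L/\varepsilon^2$. Take $\nu$ uniform if $m=1$, and $\nu=p$ otherwise.
> 3. For each pair $(s,m)$, run Doubling$(\nu,m,s,J)$ independently $\lceil4n^{6J+4}\log(1/\delta)\rceil$ times.
> 4. Return $\hat\sigma^2$, the largest of $\|\Sigma\|$ and the values $R(t)$ at the nonzero outputs $t$.

**Theorem 1.** *Proxy always satisfies $\hat\sigma^2\le\sigma^2$. With probability at least $1-\delta$, it also satisfies $\hat\sigma^2\ge(1-\varepsilon)\sigma^2$. Its running time is*

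$$n^{6\log_2(1/\varepsilon)+32}\cdot\operatorname{poly}\bigl(S,1/\varepsilon,\log(1/\delta)\bigr).$$

### 5.3 General Objectives

A multiple of the identity is wasteful when some directions matter more than others. We therefore optimize over all valid matrices. In this subsection we assume that $\Sigma$ is nonsingular, as it is after passing to the span of the support.

**Definition 1.** An *objective* is a convex, positively homogeneous function $g$ on positive semidefinite matrices such that $g(B)\le g(B')$ whenever $B\preceq B'$. It is given by an oracle for values and subgradients, together with a number $\kappa$ such that $\|B\|/\kappa\le g(B)\le\kappa\|B\|$.

All Schatten norms are objectives. So is $\operatorname{tr}(WB)$ for positive definite $W$, which measures the average size of the bound over directions with second moment $W$.

**Theorem 2.** *For every objective $g$, a randomized algorithm returns a matrix $\hat B$ such that, with probability at least $1-\delta$, $\hat B$ is valid and*

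$$g(\hat B)\le(1+\varepsilon)\min\{g(B):B\text{ is valid}\}.$$

*It uses $n^{O(\log(1/\varepsilon))}\operatorname{poly}(S,\log\kappa,\log(1/\delta))$ operations and oracle calls.*

## 6 Limits to Approximation

### 6.1 The Exponent Must Grow

Consider 3-CNF formulas on $N$ variables in which each variable occurs in at most $\Delta$ clauses. We use the randomized forms of two standard hypotheses.

- **ETH.** For some $c_0>0$ and $\Delta$, no algorithm decides satisfiability in time $O(2^{c_0N})$ (Impagliazzo, Paturi and Zane, 2001).
- **Gap-ETH.** For some $c_0,\gamma>0$ and $\Delta$, no algorithm running in time $O(2^{c_0N})$ distinguishes satisfiable formulas from those in which every assignment violates at least $\gamma N$ clauses (Dinur, 2016; Manurangsi and Raghavendra, 2017).

The next proposition encodes a formula in a distribution whose support is much smaller than the set of assignments.

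**Proposition 2.** *For all positive integers $b$ and $\Delta$, there is a constant $C$ with the following property. Let $d$ be a sufficiently large perfect square, let $N=bd$, and let $\gamma\in[1/N,1]$. From a formula as above, one can construct in randomized time $e^{O(d)}$ a symmetric distribution on at most $e^{13d}$ points of $\mathbb R^{d+1}$ such that, with probability at least $0.99$:*

*(a) if the formula is satisfiable, then $\sigma^2\ge1+\gamma^2/(1220\,C)$;*

*(b) if every assignment violates at least $\gamma N$ clauses, then $\sigma^2\le1$.*

*The constant in $O(d)$ does not depend on $b$ or $\Delta$.*

**Theorem 3.** *Under Gap-ETH, for every $c$ there is an $\varepsilon>0$ such that no randomized algorithm approximates $\sigma^2$ to relative error $\varepsilon$ in time $O(S^c)$. Under ETH, no randomized algorithm does so for all $\varepsilon$ in time $\operatorname{poly}(S,1/\varepsilon)$.*

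The same limits apply to Theorem 2, because the optimal value for $g(B)=\|B\|$ is $\sigma^2$.

### 6.2 Comparison With Mode Finding

The logarithm of a Gaussian mixture $f(t)=\sum_{i=1}^na_ie^{-|t-x_i|^2/2}$ has the form $G$ up to an additive constant. Our arguments can therefore be compared directly with the $n^{\operatorname{polylog}n}$ algorithms of Section 3.

**Corollary 1.** *A point $t$ with $f(t)\ge(1-\varepsilon)\max f$ can be found with high probability in time $n^{O(\log\log n+\log(1/\varepsilon))}\operatorname{poly}(S)$. Under Gap-ETH, no polynomial-time algorithm achieves any constant factor.*

Luo, Musco and Widdershoven (2023) prove hardness of mode finding for the box kernel and raise the corresponding question for the Gaussian kernel.

## 7 Concluding Remarks

The best quadratic bound on a finite log-partition function can be approached to any fixed accuracy in polynomial time. The contrast with fourth moments comes from the strength of (1). The inequality applies even to single support points, and this limits the variance of the optimal tilt to $2\log n$.

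Several questions remain. We show that the exponent is $O(\log(1/\varepsilon))$ and, conditionally, unbounded, but we do not determine its exact growth. The algorithm is randomized, so the matrix in Theorem 2 is valid with high probability and comes without a certificate. Finally, the exponent is too large for practical use, and we have not tried to optimize it.

---

# Supplement

## S1 Proofs

The theorems rely on the propositions and lemmas, which are proved afterwards and independently of them.

### S1.1 Theorem 1: Approximating the Variance Proxy

Every candidate value is at most $\sigma^2$, by Lemma 1 and the definition of $R$.

For the lower bound, note that multiplying $X$ by $c>0$ multiplies each $s$ and each candidate value by $c^2$. It divides each $t_j$ by $c$ and leaves the law of the sampled indices unchanged. We may therefore assume $\sigma=1$. If $\|\Sigma\|\ge1-\varepsilon$, there is nothing more to prove.

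Suppose $\|\Sigma\|<1-\varepsilon$. By Lemma 1, $R(t)\le\|\Sigma\|+\varepsilon<1$ for $0<|t|\le\varepsilon/8$. Also $R(t)\le2r/|t|$, which tends to zero at infinity. Hence $R$ attains its supremum $1$ at some $t_*$ with $|t_*|>\varepsilon/8$. This point maximizes $G$, and $G(t_*)=G(0)=0$.

Put $k=|t_*|^2/2$. Lemma 2(b) at $t=0$ gives $k=D(q_*\|p)$, so

$$\varepsilon^2/128<k\le\Lambda.$$

Let $m$ be the least member of $\{1,2,4,\dots\}$ with $m\ge L/k$.

- If $m=1$, then $\nu$ is uniform and $D(q_*\|\nu)\le L$.
- If $m>1$, then $m<2L/k<256L/\varepsilon^2$ and $mD(q_*\|\nu)=mk<2L$.

In both cases the algorithm tries this $m$, and the first condition of Proposition 1 holds.

By Lemma 1, the algorithm also tries some $s\in[1,1+\eta]$. Since $2^Jm\le M$ and $L\ge\log2>1/2$,

$$(s-1)^2|t_*|^2\le2\eta^2\Lambda=\frac1{2M}\le\frac L{2^Jm}.$$

Proposition 1 thus applies to this pair $(s,m)$. With probability at least $1-\delta$, one of the repetitions returns a point $t$ with

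$$|t-t_*|^2\le\frac{6L}{2^Jm}\le\frac{3|t_*|^2}{2^J}\le\frac\varepsilon4|t_*|^2.$$

In particular, $|t|\ge|t_*|/2$. Lemma 2(b) gives $G(t)\ge-|t-t_*|^2/2$, and so

$$R(t)\ge1-\frac{|t-t_*|^2}{|t|^2}\ge1-\varepsilon.$$

The number of pairs $(s,m)$ and the cost of one run are polynomial in $n$, $d$, $\Lambda$ and $1/\varepsilon$. Since $\Lambda=O(S)$ and $6J+4\le6\log_2(1/\varepsilon)+32$, the stated running time follows. ∎

Finite precision affects only constants. One may decrease $\eta$ to a nearby rational number, so that all iterates are rational with polynomially many bits. They satisfy $|\langle t_j,x_i\rangle|\le r^2/s\le2\Lambda$, so polynomially many bits give every sampling probability to relative error $1/M$. A run makes at most $2M$ draws, so its success probability changes by at most a constant factor. The final candidate values are needed only to an additive error that is a small multiple of $\varepsilon r^2/\Lambda$.

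### S1.2 Theorem 2: Optimizing a General Objective

Let $\varepsilon'=\varepsilon/3$, and let $\lambda>0$ be the least eigenvalue of $\Sigma$. Expanding (1) at zero shows that every valid matrix dominates $\Sigma$. The valid set is closed and contains $r^2I$. Hence a minimizer $B_*$ exists, and $\|B_*\|\le\kappa g(r^2I)\le\kappa^2r^2$.

Let $\mathcal K$ be the Frobenius ball of symmetric matrices with center $B_*+(\varepsilon'\lambda/2)I$ and radius $\varepsilon'\lambda/2$. Each $B'\in\mathcal K$ satisfies $B_*\preceq B'\preceq(1+\varepsilon')B_*$. It is therefore valid, with $g(B')\le(1+\varepsilon')g(B_*)$.

Run the ellipsoid method from the Frobenius ball of radius $2\sqrt d\,\kappa^2r^2$ about zero, which contains $\mathcal K$. At the current center $B$, cut as follows.

1. If $v^\top Bv<v^\top\Sigma v$ for some $v$, keep the matrices $B'$ with $v^\top B'v\ge v^\top\Sigma v$.
2. Otherwise $B\succeq\Sigma$. Run Proxy with accuracy $\varepsilon'$ on $B^{-1/2}X$, whose covariance has norm at most one. A result above one comes with a vector $u$ such that $t=B^{-1/2}u$ satisfies $2\psi(t)>t^\top Bt$. In that case keep the matrices with $t^\top B't\ge2\psi(t)$.
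3. If the result is at most one, record $B$. Take a subgradient $H$ of $g$ at $B$, and keep the matrices with $\langle H,B'-B\rangle\le0$.

The subgradient is nonzero, since homogeneity gives $\langle H,B\rangle=g(B)>0$.

After $T=O\bigl(d^4\log(2d\kappa^2r^2/(\varepsilon\lambda))\bigr)$ steps, the ellipsoid has smaller volume than $\mathcal K$. Some cut has then excluded a point $B'\in\mathcal K$. The first two kinds of cut retain every valid matrix, so this cut was of the third kind. The matrix $B$ recorded at that step satisfies $g(B)<g(B')\le(1+\varepsilon')g(B_*)$.

Give each call to Proxy failure probability $\delta/T$. If no call fails, Theorem 1 shows that $B/(1-\varepsilon')$ is valid for every recorded $B$. Return this rescaling of the best recorded matrix. Its objective value is at most

$$\frac{1+\varepsilon'}{1-\varepsilon'}\,g(B_*)\le(1+\varepsilon)g(B_*).$$

Finally, $\log(r^2/\lambda)$ is polynomial in $S$, and the operation count of Proxy does not depend on the locations of the points. ∎

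### S1.3 Theorem 3: The Exponent Must Grow

Fix $b$. Adding unused variables brings the number of variables to the form $bd$ with $d$ a perfect square. For large formulas this at most doubles that number, and so at most halves a constant gap $\gamma$.

Apply Proposition 2, and set $\varepsilon=\gamma^2/(4000\,C)$. Its two cases give $\sigma^2\ge1+3\varepsilon$ and $\sigma^2\le1$, and an approximation to relative error $\varepsilon$ distinguishes them. The construction time and the instance size are $e^{O(N/b)}$, with an absolute constant in the exponent.

Under Gap-ETH, $\gamma$ is constant, so $\varepsilon$ does not depend on $N$. An algorithm with running time $O(S^c)$, where $c\ge1$, would decide the gap problem in time $e^{O(cN/b)}$. This contradicts the hypothesis when $b$ is large in terms of $c$ and $c_0$.

Under ETH, take $\gamma=1/N$. Then $1/\varepsilon=O(N^2)$ for fixed $b$. An algorithm with running time $(S/\varepsilon)^c$ would decide satisfiability in time $e^{O(cN/b)}$, which is again a contradiction for large $b$. ∎

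### S1.4 Proposition 1: Success Probability of Doubling

Write $m_j=2^jm$. Let $P$ be the joint law of all the indices drawn by the procedure. Let $Q$ be the law under which these indices are instead independent with distribution $q_*$. Under either law, $t_j$ denotes the average of batch $j$ divided by $s$.

By Lemma 2(a) and (c), for $0\le j\le J$,

$$\mathrm E_Q|t_j-t_*|^2\le\frac{2L}{s^2m_j}+\Bigl(1-\frac1s\Bigr)^2|t_*|^2\le\frac{3L}{m_j}. \tag{S1}$$

The chain rule for relative entropy and Lemma 2(b) give

$$
\begin{aligned}
D(Q\|P)&=mD(q_*\|\nu)+\sum_{j=1}^Jm_j\,\mathrm E_QD(q_*\|q_{t_{j-1}})\\
&\le2L+\sum_{j=1}^J\frac{m_j}2\cdot\frac{3L}{m_{j-1}}=(3J+2)L.
\end{aligned}
$$

Let $E$ be the event that $|t_J-t_*|^2\le6L/m_J$. By (S1) and Markov's inequality, $Q(E)\ge1/2$. Applying the data processing inequality to the indicator of $E$,

$$D(Q\|P)\ge Q(E)\log\frac1{P(E)}-\log2.$$

Therefore $\log(1/P(E))\le(6J+4)L+\log4$. ∎

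### S1.5 Proposition 2: Encoding a Formula

We pass from the formula to a trigonometric polynomial, then to a Gaussian mixture, and then to a centered distribution.

**Step 1: A trigonometric polynomial.** Let $A=2^b$, and consider the Fejér kernel

$$K(y)=A^{-2}\Bigl|\sum_{l=0}^{A-1}e^{\mathrm ily}\Bigr|^2.$$

Its translates $K(y-2\pi a/A)$, $0\le a<A$, are nonnegative and sum to one. At $y=2\pi a/A$, the $a$th translate equals one. For $1\le j\le b$, let $u_j(y)$ be the sum of those translates for which the $j$th binary digit of $a$ is one. Then $0\le u_j\le1$, and $(u_1(y),\dots,u_b(y))$ takes every value in $\{0,1\}^b$ on $[0,2\pi]$.

Index the Boolean variables by pairs $(i,j)$ with $i\le d$ and $j\le b$. For $t\in\mathbb R^d$, let $V(t)$ be the expected number of violated clauses when the variables are independently true with probabilities $u_j(t_i)$. In case (a), $V(t_\circ)=0$ for some $t_\circ\in[0,2\pi]^d$, and $|t_\circ|\le7\sqrt d$. In case (b), $V\ge\gamma N\ge\gamma d$ everywhere.

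The function $V$ is a sum of at most $\Delta bd$ trigonometric polynomials. Each involves at most three coordinates and, up to relabeling, belongs to a finite list determined by $b$. Each coordinate appears in at most $\Delta b$ of them.

Obtain $h$ from $V$ by multiplying the coefficient of $e^{\mathrm i\langle\omega,t\rangle}$ by $e^{|\omega|^2/2}$. This acts on each summand separately and does not change which coordinates it involves. For a standard Gaussian vector $Z$ and some $C=C(b,\Delta)\ge1$, we therefore have

$$\mathrm E\,h(t+Z)=V(t),\qquad |h|\le Cd,\qquad|\nabla h|^2\le Cd.$$

Set $w=e^{-\gamma h/C}$ and $\tau=\gamma^2d/(8C)$. Then $w\le e^d$, and

$$\frac1{8Cb^2d}\le\tau\le\frac d8. \tag{S2}$$

In case (a), Jensen's inequality gives $\mathrm E\,w(t_\circ+Z)\ge1$. In case (b), we use the Gaussian concentration inequality: $\mathrm E\,e^{\phi(Z)}\le e^{\mathrm E\phi(Z)+c^2/2}$ for every $c$-Lipschitz function $\phi$. For every $t$, it gives

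$$\mathrm E\,w(t+Z)\le\exp\Bigl(-\frac{\gamma^2d}C+\frac{\gamma^2d}{2C}\Bigr)=e^{-4\tau}.$$

**Step 2: A finite Gaussian mixture.** Let $\Omega$ be the ball of radius $12\sqrt d$ about zero, and define

$$F(t)=(2\pi)^{-d/2}\int_\Omega w(y)\,e^{-|y-t|^2/2}\,dy.$$

Since $\Pr(|Z|>5\sqrt d)\le e^{-8d}$, we have $F(t_\circ)\ge1-e^{-7d}$ in case (a). In case (b), $F\le e^{-4\tau}$.

Draw $\ell=\lceil100e^{12d}\rceil$ independent uniform points $y_j$ from $\Omega$. Put

$$a_j=\frac{(2\pi)^{-d/2}\operatorname{vol}(\Omega)\,w(y_j)}\ell,\qquad f(t)=\sum_{j=1}^\ell a_je^{-|y_j-t|^2/2}.$$

Then $\mathrm Ef=F$. Because $(2\pi)^{-d/2}\operatorname{vol}(\Omega)\le(12\sqrt e)^d\le e^{3d}$, we also have $a_j\le e^{4d}/\ell$.

The Gaussian kernel is positive definite, so there are unit vectors $k_y$ in a Hilbert space with $\langle k_y,k_t\rangle=e^{-|y-t|^2/2}$. By the Cauchy–Schwarz inequality and independence,

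$$\mathrm E\sup_t|f(t)-F(t)|^2\le\mathrm E\Bigl\|\sum_j\bigl(a_jk_{y_j}-\mathrm E[a_jk_{y_j}]\bigr)\Bigr\|^2\le\frac{e^{8d}}\ell.$$

With probability at least $0.99$, it follows that $\sup|f-F|\le e^{-2d}$. We work on this event.

Rounding the $y_j$ toward zero and decreasing the $a_j$ slightly, both at a precision of $O(d)$ bits, changes $f$ uniformly by at most a further $e^{-2d}$. We use this freedom to make the points and probabilities in Step 3 rational. By (S2), for large $d$,

$$f(t_\circ)\ge e^{-\tau}\ \text{ in case (a)},\qquad \sup f\le e^{-3\tau}\ \text{ in case (b)}. \tag{S3}$$

**Step 3: A centered distribution.** Let $\rho=16\sqrt d$, and set

$$\theta_j=a_j\exp\bigl(2\tau-|y_j|^2/2-\rho^2/2\bigr),\qquad\Theta=\sum_j\theta_j\le e^{-123d}.$$

Let $X$ take each of the values $\pm(y_j,\rho)$ with probability $\theta_j$, and let it be zero otherwise. Then $X$ is symmetric and $|X|\le20\sqrt d$. It has at most $2\ell+1\le e^{13d}$ support points for large $d$, and it is constructed in time $\ell\cdot\operatorname{poly}(d)$ for fixed $b$ and $\Delta$.

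For $v=(t,z)\in\mathbb R^d\times\mathbb R$, completing squares gives

$$\mathrm E\,e^{\langle v,X\rangle}=1-2\Theta+e^{2\tau+|v|^2/2}\Bigl[f(t)e^{-(z-\rho)^2/2}+f(-t)e^{-(z+\rho)^2/2}\Bigr]. \tag{S4}$$

In case (a), take $v=(t_\circ,\rho)$, so that $|v|^2\le305d$. By (S3) and (S4), $\psi(v)\ge\tau+|v|^2/2$. Hence

$$\sigma^2\ge1+\frac{2\tau}{305d}=1+\frac{\gamma^2}{1220\,C}.$$

In case (b), first suppose $|v|\ge\sqrt d$. At least one of $|z-\rho|$ and $|z+\rho|$ is at least $\rho$. Equations (S2)–(S4) then give, for large $d$,

$$e^{-|v|^2/2}\,\mathrm E\,e^{\langle v,X\rangle}\le e^{-d/2}+e^{-\tau}\bigl(1+e^{-128d}\bigr)\le1.$$

Next suppose $|v|\le\sqrt d$. We use symmetry and the inequality $\cosh(cy)-1\le c^2(\cosh y-1)$ for $0\le c\le1$, with $c=|v|/\sqrt d$ and $y=20d$:

$$\mathrm E\,e^{\langle v,X\rangle}\le1+2\Theta\bigl(\cosh(20\sqrt d\,|v|)-1\bigr)\le1+\frac{2\Theta e^{20d}}d|v|^2\le e^{|v|^2/2}.$$

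Thus $\sigma^2\le1$. ∎

### S1.6 Corollary 1: Modes of Gaussian Mixtures

Take $p_i$ proportional to $a_ie^{-|x_i|^2/2}$, so that $\log f-G$ is constant. Apply Proposition 1, which does not require centering, with $\nu$ uniform, $m=s=1$ and $J=\lceil\log_2(3L/\varepsilon)\rceil$. By Lemma 2(b), a successful run has $G(t_J)\ge G(t_*)-\varepsilon$. The best of $O(n^{6J+4}\log(1/\delta))$ runs therefore has the required value with probability at least $1-\delta$.

For the second claim, use the mixture $f$ of Section S1.5 with constant $\gamma$. The two cases in (S3) differ by the factor $e^{2\tau}$, which tends to infinity with $d$. Evaluating $f$ at a constant-factor approximate mode distinguishes them. A polynomial-time algorithm would then contradict Gap-ETH for large $b$, as in Section S1.3. ∎

### S1.7 Lemma 1: Elementary Bounds

Expanding (1) at zero gives $\|\Sigma\|\le\sigma^2$. Hoeffding's lemma, applied to $\langle t,X\rangle\in[-r|t|,r|t|]$, gives $\sigma^2\le r^2$. Taking $t=x_i/\sigma^2$ in the inequality $p_ie^{\langle t,x_i\rangle}\le e^{\sigma^2|t|^2/2}$ gives $|x_i|^2\le2\sigma^2\Lambda$.

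Now let $\sigma=1$, $u=|t|\in(0,1]$ and $Y=\langle t,X\rangle/u$. Then $\mathrm E\,e^{|Y|}\le2e^{1/2}<4$. The exponential series gives

$$\psi(t)\le\mathrm E\,e^{uY}-1\le\tfrac12u^2\,\mathrm EY^2+u^3\,\mathrm E\,e^{|Y|}\le\tfrac12u^2\bigl(\|\Sigma\|+8u\bigr).\qquad∎$$

### S1.8 Lemma 2: The Optimal Tilt

Part (a) is the equation $\nabla G(t_*)=0$. Using it,

$$D(q_*\|q_t)=\psi(t)-\psi(t_*)-\langle t-t_*,t_*\rangle=G(t)-G(t_*)+\tfrac12|t-t_*|^2,$$

which is part (b).

For part (c), keeping only the $i$th term of the sum in $\psi(x_i)$ gives

$$\log p_i+\tfrac12|x_i|^2\le G(x_i)\le G(t_*).$$

Consequently,

$$\log q_*(i)=\log p_i+\tfrac12|x_i|^2-G(t_*)-\tfrac12|x_i-t_*|^2\le-\tfrac12|x_i-t_*|^2.$$

Averaging under $q_*$ bounds $\sum_iq_*(i)|x_i-t_*|^2$ by twice the entropy of $q_*$, and hence by $2\log n$. ∎
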